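\documentclass{elsarticle}
\usepackage{amsmath,amsfonts,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{DEF}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\begin{abstract}
We study boundaries whose deviation from minimality in a ball is bounded by a power of the mass that a fixed measure gives to that ball. We prove that, away from the usual small singular set, they are locally bi-Lipschitz images of a hyperplane. In particular, De Giorgi's conjecture on sets with variational mean curvature in $L^n$ holds in every dimension, and so does its non-local analogue. The same method gives a bi-Lipschitz version of Allard's theorem for integral $m$-varifolds with mean curvature in $L^m$, for every $m\geq 2$ and in any codimension.
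\end{abstract}

\title{Bi-Lipschitz regularity for almost minimal boundaries at the critical exponent and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

This article concerns almost minimal boundaries at the point where their $C^1$ regularity theory breaks down. The model case is a set $E\subset\R^n$ which locally minimizes
\begin{equation*}
J_s(E)-\int_E H(x)\,dx,\qquad H\in L^{n/s},
\end{equation*}
where $J_1$ is the perimeter and $J_s$, $0<s<1$, is the non-local energy of \cite{CRS10}. The function $H$ is called a variational $s$-mean curvature of $E$. Its $L^{n/s}$ norm is scale invariant, so the deviation of $E$ from minimality tends to zero in small balls, but at no definite rate.

We call a set $\Sigma$ an \emph{$L$-bi-Lipschitz $m$-disc in a ball $B$} if $\Sigma\cap B=\Phi(\R^m\times\{0\})\cap B$ for some homeomorphism $\Phi$ of $\R^n$ such that $\Phi$ and $\Phi^{-1}$ are $L$-Lipschitz. Let $n_s$ be the lowest dimension in which $J_s$ has a singular minimizing cone. Thus $n_1=8$, and $n_s\geq 3$ for $s<1$ by \cite{SV13}. Our main result is the following.

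\begin{thm}\label{thm main}
Let $n\geq2$, $s\in(0,1]$, and let $E$ have a variational $s$-mean curvature $H\in L^{n/s}(\Omega)$ in an open set $\Omega\subset\R^n$. There is a relatively closed set $S_E\subset\partial E\cap\Omega$, empty if $n<n_s$ and of Hausdorff dimension at most $n-n_s$ otherwise, with this property: for every $x\in(\partial E\cap\Omega)\setminus S_E$ and every $\eta>0$, the boundary $\partial E$ is a $(1+\eta)$-bi-Lipschitz $(n-1)$-disc in some ball centered at $x$.

The same holds if $H$ lies in a Lorentz space $L^{n/s,q}(\Omega)$ with $q<\infty$, and more generally if $E$ is $(J_s,\mu,a)$-minimal in $\Omega$ in the sense of Section 2.
\end{thm}

There is a parallel statement which requires no minimality.

\begin{thm}\label{thm allard}
Let $2\leq m<n$. There is $\delta=\delta(n)>0$, and for every $\eta>0$ there are $\epsilon,r_0>0$ depending on $n$ and $\eta$, such that the following holds. Let $V$ be an integral $m$-varifold in $B_1\subset\R^n$ with generalized mean curvature $H$, and suppose
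\begin{equation*}
0\in\spt\|V\|,\qquad \|V\|(B_1)\leq(1+\delta)\omega_m,\qquad \int_{B_1}|H|^m\,d\|V\|\leq\epsilon .
\end{equation*}
Then $\spt\|V\|$ is a $(1+\eta)$-bi-Lipschitz $m$-disc in $B_{r_0}$.
\end{thm}

Above the critical exponents one has $C^{1,\alpha}$ regularity. This is due to Massari \cite{M75} for the perimeter, to Allard \cite{A72} for varifolds, and to Caputo and Guillen \cite{CG10} for $s<1$. At the critical exponent the boundary may spiral, so it need not be a graph in any direction \cite{GMT93}. For $s=1$, De Giorgi conjectured that it still has local bi-Lipschitz parametrizations away from a singular set (see \cite{P98,AP99}). Paolini \cite{P98} and Ambrosio and Paolini \cite{AP99} obtained bi-H\"older parametrizations, with any exponent less than one, outside a set of dimension $n-8$. The conjecture itself was proved for $n=2$ in \cite{AP99}. As far as we know it has remained open for all $n\geq3$, and Theorem \ref{thm main} settles it.

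For $m=2$, bi-Lipschitz regularity under the critical Allard condition was proved by Bi and Zhou \cite{BZ22}. This followed the work of Toro \cite{T94} and of M\"uller and \v Sver\'ak \cite{MS95} on surfaces with square integrable second fundamental form. These arguments are two dimensional, and we are not aware of a bi-Lipschitz result for $m\geq3$. Theorem \ref{thm allard} also extends Toro's theorem on graphs of $W^{2,2}(\R^2)$ functions to $W^{2,m}(\R^m)$, see Corollary \ref{cor graphs}.\\

As in \cite{CG10}, the flatness of an almost minimal boundary is governed by an auxiliary modulus $\hat\rho$, built from a \emph{fractional power} of its deviation from minimality. In \cite{CG10} the deviation depends only on the radius, and regularity comes from adding up the flatness over all scales. Here the deviation in $B_r(x)$ is a power of $\mu(B_r(x))$ for a measure $\mu$, and the appropriate auxiliary modulus is
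\begin{equation}\label{eqn rho hat}
\hat\rho(x,r)=M(x,r)^\alpha,\qquad M(x,r)=\int_{\R^n}\frac{r}{r+|x-y|}\,d\mu(y).
\end{equation}
Both theorems follow from a criterion in which the value of the power $\alpha$ is irrelevant. Below, $\beta_\Sigma(x,r)$ is the scale invariant, two-sided distance from $\Sigma$ to $m$-planes in $B_r(x)$.

\begin{thm}\label{thm criterion}
Let $1\leq m<n$ and $\alpha\in(0,1]$. There are $\epsilon_0,C>0$, depending on $n$ and $\alpha$, such that the following holds. Let $\Sigma\subset\R^n$ be closed with $0\in\Sigma$, let $\mu$ be a Borel measure with $\mu(\R^n)\leq\epsilon_0$, and suppose
\begin{equation*}
\beta_\Sigma(x,r)\leq\hat\rho(x,r)\qquad\mbox{for all } x\in\Sigma\cap B_{100},\ 0<r\leq100 .
\end{equation*}
Then $\Sigma$ is a $(1+C\mu(\R^n)^\alpha)$-bi-Lipschitz $m$-disc in $B_1$.
\end{thm}

The main obstacle is that $\hat\rho$ need not be summable over scales, nor need any power of it. Reifenberg's method \cite{R60} builds a parametrization by composing one small deformation for each dyadic scale. Toro \cite{T95} and David and Toro \cite{DT12} showed that the result is bi-Lipschitz if the squares of the flatness numbers have bounded sums, but this condition can fail under the hypothesis of Theorem \ref{thm main} (see Example 3).

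We use instead the freedom left in the choice of the deformations. At scale $r$, the deformation can be made infinitesimally rigid at one point in each ball of radius about $r$. If $\mu$ is concentrated near a point, we choose that point. If $\mu$ is spread out, then $M(x,\cdot)$ changes by a definite factor at this scale. In both cases the distortion is bounded by the \emph{increment} $\hat\rho(x,2r)-\hat\rho(x,r)$, and the increments telescope. To know where the chosen points have been moved, we construct the deformations from the finest scale to the coarsest.

\bigskip
\textbf{Remark.} The idea of untwisting a surface by rotations which vary slowly with the scale is already present in \cite{T94}. A small measure plays a comparable role in the work of Bonk, Heinonen and Saksman \cite{BHS08} on conformal metrics.\\

Sections 2 and 3 contain the definitions, the results we quote about almost minimal sets, and some examples. In Section 4 we bound the flatness by a power of the deviation. Sections 5 and 6 are the core of the paper and prove Theorem \ref{thm criterion}. Theorem \ref{thm main} is deduced in Section 7, and Theorem \ref{thm allard} in Section 8.

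\section{Definitions and notation}

Balls are open, $B_r=B_r(0)$, and $\omega_m$ is the volume of the unit ball of $\R^m$. Matrices carry the operator norm. For a measurable set $E$, we let $\partial E$ be the set of points all of whose neighborhoods meet both $E$ and $E^c$ in positive measure.

\begin{DEF}
Fix $m<n$. For $x\in\Sigma\subset\R^n$, we say that an $m$-plane $P\ni x$ approximates $\Sigma$ within $h$ in $B_r(x)$ if
\begin{equation*}
\dist(y,P)\leq h\ \ \mbox{for } y\in\Sigma\cap B_r(x),\qquad \dist(y,\Sigma)\leq h\ \ \mbox{for } y\in P\cap B_r(x).
\end{equation*}
The flatness $\beta_\Sigma(x,r)$ is the least value of $h/r$ for which there is such a plane. For boundaries, $m=n-1$.
\end{DEF}

Clearly $\beta_\Sigma\leq1$. For $t\leq r$ and $y\in\Sigma\cap B_{r/4}(x)$ we have
\begin{equation}\label{eqn beta}
\beta_\Sigma(x,t)\leq\frac rt\,\beta_\Sigma(x,r),\qquad \beta_\Sigma(y,r/4)\leq8\,\beta_\Sigma(x,r).
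\end{equation}

For a ball $B$, let $J_1(E;B)$ be the perimeter of $E$ in $B$. For $s\in(0,1)$, let
\begin{equation*}
J_s(E;B)=\iint_{(E\times E^c)\setminus(B^c\times B^c)}\frac{dx\,dy}{|x-y|^{n+s}} .
\end{equation*}
In the next definition the energies of $E$ and $F$ are assumed finite in the balls considered.

\begin{DEF}\label{def minimal}
Let $\Omega$ be open.
\begin{enumerate}
\item $E$ has variational $s$-mean curvature $H$ in $\Omega$ if, whenever $E\Delta F\Subset B\Subset\Omega$,
\begin{equation*}
J_s(E;B)-\int_{E\cap B}H\,dx\leq J_s(F;B)-\int_{F\cap B}H\,dx .
\end{equation*}
\item $E$ is $\Lambda$-minimal in $\Omega$ if $J_s(E;B)\leq J_s(F;B)+\Lambda|E\Delta F|$ whenever $E\Delta F\Subset B\Subset\Omega$.
\item Let $a>0$ and let $\mu$ be a finite Borel measure without atoms. $E$ is $(J_s,\mu,a)$-minimal in $\Omega$ if, whenever $E\Delta F\Subset B_r(x)\Subset\Omega$,
\begin{equation*}
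J_s(E;B_r(x))\leq J_s(F;B_r(x))+\mu(B_r(x))^a\,r^{n-s}.
\end{equation*}
\end{enumerate}
\end{DEF}

A $\Lambda$-minimal set is almost minimal in the sense of \cite{CG10}, with modulus $\rho(t)=\omega_n\Lambda t^s$. We use the following known facts about such sets. For $s=1$ see \cite{T84} and \cite[Part III]{M12}. For $s<1$ see \cite[Sections 4 and 6]{CG10}, also \cite[Section 3]{FFMMM15} and \cite{DSVV26}. The statement about $G$ comes from the dimension reduction in \cite{CRS10}.

\begin{thm}\label{thm known}
There are $c_0,\alpha_0\in(0,1)$ and $C_0$, depending on $n$ and $s$, with the following properties.
\begin{enumerate}
\item If $F$ is $\Lambda$-minimal in $B_r(x)$, $\Lambda r^s\leq c_0$ and $x\in\partial F$, then both $F\cap B_r(x)$ and $B_r(x)\setminus F$ have measure at least $c_0r^n$.
\item If in addition $\beta_{\partial F}(x,r)\leq c_0$, then $\partial F$ is a $C^{1,\alpha_0}$ graph near $x$, and $\beta_{\partial F}(x,\theta r)\leq C_0\theta^{\alpha_0}$ for all $\theta\in(0,1]$.
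\item If $F_k$ is $\Lambda_k$-minimal in $B_{R_k}$, with $\Lambda_k\to0$ and $R_k\to\infty$, then a subsequence converges in $L^1_{loc}$ to a set $G$ which is $0$-minimal in $\R^n$. The boundaries converge locally in the Hausdorff sense. Moreover, $\partial G$ is $C^1$ outside a closed set, which is empty if $n<n_s$ and has dimension at most $n-n_s$ otherwise.
\end{enumerate}
\end{thm}

Finally, we record some elementary properties of the functions in \eqref{eqn rho hat}. They are continuous, and nondecreasing in $r$. Comparing the integrands gives
\begin{equation}\label{eqn doubling}
M(x,r)\leq\mu(\R^n),\qquad M(x,2r)\leq2M(x,r),\qquad M(y,t)\leq200\,M(x,r),
\end{equation}
the last inequality being valid when $|x-y|\leq100r$ and $t\leq100r$.

\section{Examples}

\textbf{Example 1. [Curvature in $L^{n/s}$]} Let $E$ have variational $s$-mean curvature $H\in L^p(\Omega)$, $p=n/s$. If $E\Delta F\Subset B=B_r(x)$, then
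\begin{equation*}
J_s(E;B)-J_s(F;B)\leq\int_B|H|\,dx\leq C\Big(\int_B|H|^p\,dx\Big)^{1/p}r^{n-s}.
\end{equation*}
So $E$ is $(J_s,\mu,1/p)$-minimal, with $\mu$ a multiple of $|H|^p\,dx$.

\bigskip
\textbf{Example 2. [Curvature in Lorentz spaces]} Suppose only that $H\in L^{p,q}(\Omega)$ with $q<\infty$. These spaces increase with $q$, so we may take $q\geq p$. Set $A_k=\{|H|>2^k\}$ for $k\in\mathbb Z$, and
\begin{equation*}
\mu=\sum_k2^{kq}|A_k|^{q/p-1}\chi_{A_k}\,dx .
\end{equation*}
The total mass is $\sum_k2^{kq}|A_k|^{q/p}<\infty$. For every ball $B=B_r(x)$ and every $k$ we have $2^{kq}|A_k\cap B|^{q/p}\leq\mu(B)$. Hence the weak $L^p$ norm of $H$ on $B$ is at most $2\mu(B)^{1/q}$, and $\int_B|H|\leq C\mu(B)^{1/q}r^{n-s}$. So $E$ is $(J_s,C\mu,1/q)$-minimal.

Theorem \ref{thm main} is false for $q=\infty$. Take $s=1$, $n\leq7$ and the double cone $E=\{|x_n|>|x'|\}$, whose boundary is not a manifold at the origin. Extend its outer normal to a $0$-homogeneous field $\xi$, smooth away from $0$, with $|\xi|\leq1$. By the divergence theorem $H=\operatorname{div}\xi$ is a variational mean curvature of $E$, and $|H|\leq C/|x|$.

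\bigskip
\textbf{Example 3. [The flatness need not be square summable]} Let $s=1$ and $n\geq3$. Take $\varphi\in C_c^\infty(B_2\setminus\overline{B}_1)$ with $|\nabla\varphi|\leq1/2$, not identically zero on $\{x_n=0\}$. Put
\begin{equation*}
u(x)=x_n-\sum_{j\geq1}j^{-1/2}4^{-j}\varphi(4^jx),\qquad E=\{u<0\}.
\end{equation*}
As before, $H=\operatorname{div}(\nabla u/|\nabla u|)$ is a variational mean curvature of $E$, and $\int|H|^n\leq C\sum j^{-n/2}<\infty$. On the other hand, $\partial E$ agrees with $\{x_n=0\}$ for $2<4^j|x|<3$, and reaches a height comparable to $j^{-1/2}4^{-j}$ inside that annulus. Thus $\beta_{\partial E}(0,3\cdot4^{-j})\geq cj^{-1/2}$, and the square summability condition of \cite{T95,DT12} fails.

\section{First estimates: flatness is bounded by a power of the deviation}

In this section $E$ is $(J_s,\mu,a)$-minimal in $\Omega$, all balls are compactly contained in $\Omega$, and constants depend only on $n$ and $s$. Theorem \ref{thm known} does not apply to $E$ itself. We apply it to a nearby set, found by a penalization in the manner of Ekeland \cite{E74}.

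\begin{lem}\label{lem comparison}
Let $\rho>0$ and $\mu(B_r(x))^a\leq\rho$. There is a set $F$ which is $\Lambda$-minimal in $B_{3r/4}(x)$, with $\Lambda=\sqrt\rho\,r^{-s}$, and satisfies $|E\Delta F|\leq\sqrt\rho\,r^n$.
\end{lem}

\begin{proof}
By the direct method there is a minimizer $F$ of $J_s(F;B_r(x))+\Lambda|E\Delta F|$ among the sets which agree with $E$ outside $B_{3r/4}(x)$. By the triangle inequality it is $\Lambda$-minimal in $B_{3r/4}(x)$. Moreover,
\begin{equation*}
\Lambda|E\Delta F|\leq J_s(E;B_r(x))-J_s(F;B_r(x))\leq\rho\,r^{n-s}.\qedhere
\end{equation*}
\end{proof}

\begin{lem}\label{lem density}
There are $c_1,\rho_1>0$ and $C$ such that the following holds when $\mu(B_r(x))^a\leq\rho\leq\rho_1$.
\begin{enumerate}
\item If $x\in\partial E$, then both $E\cap B_r(x)$ and $B_r(x)\setminus E$ have measure at least $c_1r^n$.
\item Let $F$ be as in Lemma \ref{lem comparison} and $h=C\rho^{1/(2n)}$. Then every point of $\partial E\cap B_{5r/8}(x)$ is within $hr$ of $\partial F$, and every point of $\partial F\cap B_{5r/8}(x)$ is within $hr$ of $\partial E$.
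\end{enumerate}
\end{lem}

\begin{proof}
Take $c_1=4^{-n-1}c_0$ and $\sqrt{\rho_1}\leq4^{-n}c_1$. Suppose that $|E\cap B_r(x)|\leq c_1r^n$. Then $|F\cap B_r(x)|<c_0(r/4)^n$. By Theorem \ref{thm known}(1), $\partial F$ misses $B_{r/2}(x)$, and so $|F\cap B_{r/2}(x)|=0$. Therefore
\begin{equation*}
|E\cap B_{r/4}(y)|\leq\sqrt{\rho_1}\,r^n\leq c_1(r/4)^n\qquad\mbox{for all } y\in B_{r/4}(x).
\end{equation*}
We may repeat the argument in the balls $B_{4^{-k}r}(y)$, and find that no such $y$ is a density point of $E$. Hence $|E\cap B_{r/4}(x)|=0$ and $x\notin\partial E$. The same applies to $E^c$, which proves (1).

For (2), decrease $\rho_1$ so that $h\leq1/8$. Suppose a ball of radius $hr$ is centered at a point of one boundary in $B_{5r/8}(x)$ and misses the other boundary. Then (1) or Theorem \ref{thm known}(1) gives $|E\Delta F|\geq c_1h^nr^n$. This is impossible if $C^nc_1>1$.
\end{proof}

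\begin{prop}\label{prop two scales}
There are $\delta_2,\rho_2\in(0,1)$ and $A$ such that the following holds. Let $x_0\in\partial E$, $\beta_{\partial E}(x_0,4R)\leq\delta_2$ and $\mu(B_{4R}(x_0))^a\leq\rho_2$. Then, with $\Sigma=\partial E$ and $\alpha=\min\{\alpha_0,a/(2n)\}$,
\begin{equation}\label{eqn two scales}
\beta_\Sigma(x,\theta r)\leq A\left(\theta^\alpha+\theta^{-1}\mu(B_r(x))^\alpha\right)
\end{equation}
for all $x\in\Sigma\cap B_R(x_0)$, $r\in(0,R]$ and $\theta\in(0,1]$.
\end{prop}

\begin{proof}
We first claim that there is $\delta_1>0$ such that, if $x\in\partial E$, $\beta_{\partial E}(x,r)\leq\delta_1$ and $\mu(B_r(x))^a\leq\rho$ with $\rho$ small, then
\begin{equation}\label{eqn one step}
\beta_{\partial E}(x,\theta r)\leq C\left(\theta^{\alpha_0}+\theta^{-1}\rho^{1/(2n)}\right)\qquad\mbox{for all }\theta\in(0,1].
\end{equation}
Let $F$ and $h$ be as in Lemma \ref{lem density}. Since $\beta_{\partial E}\leq1$, we may assume $4h\leq\theta\leq1/8$. Pick $x'\in\partial F$ with $|x-x'|\leq hr$. By Lemma \ref{lem density}(2),
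\begin{equation*}
\beta_{\partial F}(x',r/4)\leq C(\delta_1+h)\leq c_0 .
\end{equation*}
Theorem \ref{thm known}(2) gives $\beta_{\partial F}(x',2\theta r)\leq C\theta^{\alpha_0}$. Translate the corresponding plane so that it passes through $x$. By Lemma \ref{lem density}(2) again, it approximates $\partial E$ within $C(\theta^{1+\alpha_0}+h)r$ in $B_{\theta r}(x)$. This is \eqref{eqn one step}.

Now choose $\theta_1\in(0,1)$, and then $\rho_2$, so that the right side of \eqref{eqn one step} is at most $\delta_1$ for $\theta=\theta_1$ and $\rho=\rho_2$. Put $\delta_2=\delta_1/8$. For $x\in\partial E\cap B_R(x_0)$, \eqref{eqn beta} gives $\beta_{\partial E}(x,R)\leq\delta_1$. By induction, $\beta_{\partial E}(x,\theta_1^kR)\leq\delta_1$ for all $k\geq0$. Given $r\leq R$, let $r'$ be the radius of the form $\theta_1^kR$ in $(\theta_1r,r]$. If $\theta r\leq r'$, then \eqref{eqn two scales} follows from \eqref{eqn one step} in $B_{r'}(x)$. Otherwise $\theta>\theta_1$, and \eqref{eqn two scales} is trivial for large $A$.
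\end{proof}

\section{Passing from one scale to the next}

Throughout this section we assume the hypotheses of Theorem \ref{thm criterion}, with $\mu\neq0$ since the other case is trivial. We set
\begin{equation*}
K=\Sigma\cap\overline B_2,\qquad r_j=2^{-j},\qquad \delta=\mu(\R^n)^\alpha ,
\end{equation*}
so that $\hat\rho\leq\delta$. Constants depend only on $n$ and $\alpha$, and $\delta$ is as small as needed.

The first lemma selects the points at which the deformation will be rigid. It is the only place where it matters that $\hat\rho$ comes from a measure.

\begin{lem}\label{lem selection}
For every $r>0$ there is a finite set $Z\subset K$, with mutual distances at least $5r$, such that for each $x\in K$ there is $z\in Z\cap B_{5r}(x)$ with
\begin{equation}\label{eqn selection}
\hat\rho(x,r)\,\frac{|x-z|}{r}\leq C\big(\hat\rho(x,2r)-\hat\rho(x,r)\big).
\end{equation}
\end{lem}

\begin{proof}
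Consider the continuous function
\begin{equation*}
W(x)=M(x,2r)-M(x,r)=\int w(|x-y|)\,d\mu(y),\qquad w(t)=\frac{rt}{(r+t)(2r+t)} .
\end{equation*}
Let $z_1$ minimize $W$ on $K$. Inductively, let $z_{i+1}$ minimize $W$ on the compact set $K\setminus\bigcup_{l\leq i}B_{5r}(z_l)$, until this set is empty. Let $Z=\{z_i\}$. Given $x\in K$, let $z$ be the first of these points with $|x-z|<5r$. Then $W(z)\leq W(x)$.

We claim that for every $y\in\R^n$,
\begin{equation*}
\frac{|x-z|}{r}\cdot\frac{r}{r+|x-y|}\leq C\big(w(|x-y|)+w(|z-y|)\big).
\end{equation*}
If $|x-y|\leq2r$, this follows from $|x-z|\leq|x-y|+|z-y|$, because $w(t)\geq t/(72r)$ for $t\leq7r$. If $|x-y|>2r$, it follows from $|x-z|<5r$, because $w(t)\geq\frac12\frac{r}{r+t}$ for $t\geq2r$. Integrating in $y$,
\begin{equation*}
\frac{|x-z|}{r}\,M(x,r)\leq C\big(W(x)+W(z)\big)\leq2C\,W(x).
\end{equation*}
Finally, by concavity and \eqref{eqn doubling},
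\begin{equation*}
\hat\rho(x,2r)-\hat\rho(x,r)\geq\alpha M(x,2r)^{\alpha-1}W(x)\geq\frac\alpha2M(x,r)^{\alpha-1}W(x).
\end{equation*}
The last two inequalities give \eqref{eqn selection}.
\end{proof}

Next we smooth $\Sigma$ at scale $r=r_j$, $j\geq0$. For $x\in K$, let $P_x$ be a plane realizing $\beta_\Sigma(x,100r)$, and let $p_x$ be the orthogonal projection onto it. For a map $f$ we write $f=O_k(x)$ on a set if
\begin{equation*}
r^{i-1}|D^if|\leq C\hat\rho(x,r)\quad\mbox{there, for } 0\leq i\leq k .
\end{equation*}
Let $y\in K$ with $|x-y|\leq70r$. By \eqref{eqn doubling}, each point of $P_y\cap B_r(y)$ is within $C\hat\rho(x,r)r$ of $\Sigma\cap B_{100r}(x)$, and hence of $P_x$. The two planes have the same dimension, so
\begin{equation}\label{eqn planes}
p_y=p_x+O_4(x)\quad\mbox{on } B_{100r}(x).
\end{equation}
For the same reason, \eqref{eqn planes} holds if $P_y$ is the plane chosen at scale $r/2$.

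The approximating surfaces will be zero sets of averaged projections, a device used in \cite{FMN16} and \cite{N20}.

\begin{lem}\label{lem surfaces}
There are smooth $m$-dimensional submanifolds $\Sigma_j$, with $\Sigma_0$ a plane, such that for $r=r_j$ and every $x\in K$:
\begin{enumerate}
\item in $B_{29r}(x)$, $\Sigma_j$ coincides with the graph over $P_x$ of a function which is $O_4(x)$;
\item the nearest point projections $\pi_j$ and $\pi_{j+1}$ onto $\Sigma_j$ and $\Sigma_{j+1}$ are well defined and smooth on $B_{6r}(x)$, and both equal $p_x+O_2(x)$ there.
\end{enumerate}
\end{lem}

\begin{proof}
For $j=0$ take $\Sigma_0=P_0$ and use \eqref{eqn planes}. For $j\geq1$, let $\{x_i\}$ be a maximal $r$-separated subset of $K$. Let $\{\varphi_i\}$ be a smooth partition of unity on $U=\{\dist(\cdot,K)<30r\}$, with $\varphi_i=0$ outside $B_{32r}(x_i)$ and $|D^k\varphi_i|\leq C_kr^{-k}$. On $U$ define
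\begin{equation*}
p=\sum_i\varphi_i\,p_{x_i},\qquad N=\sum_i\varphi_i\,(I-Dp_{x_i}).
\end{equation*}
Fix $x\in K$, and let $N_x=I-Dp_x$ be the projection onto the normal space of $P_x$. By \eqref{eqn planes}, on $B_{30r}(x)$ we have $p=p_x+O_4(x)$ and $r(N-N_x)=O_4(x)$.

Let $\Pi(y)$ be the spectral projection of the symmetric matrix $N(y)$ for the eigenvalues larger than $1/2$. Near $N_x$ this is a smooth function of the matrix, so $r(\Pi-N_x)=O_4(x)$. Set
\begin{equation*}
\Sigma_j=\{y\in U:\ \Pi(y)(y-p(y))=0\}.
\end{equation*}
On $B_{30r}(x)$, $N_x$ is injective on the range of $\Pi(y)$. So there $\Sigma_j$ is the zero set of
\begin{equation*}
N_x\Pi(y)(y-p(y))=y-p_x(y)+O_4(x).
\end{equation*}
The contraction principle on each fiber of $p_x$, together with the implicit function theorem, gives (1).

Write the graph as $(y',f(y'))$, in coordinates centered at $x$ and adapted to $P_x$. Its normal coordinate map
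\begin{equation*}
(y',v)\mapsto(y'-Df(y')^Tv,\ f(y')+v)
\end{equation*}
is $\id+O_3(x)$ on $B_{29r}(x)$. Inverting it, we find that $\pi_j$ is smooth on $B_{12r}(x)$ and equals $p_x+O_2(x)$ there. The same statement at scale $r/2$, combined with \eqref{eqn planes}, gives the assertion about $\pi_{j+1}$.
\end{proof}

\begin{lem}\label{lem step}
Let $r=r_j$. Let $Y\subset\Sigma_{j+1}$ be a finite set of points within $r$ of $K$, with mutual distances at least $4r$. There is a diffeomorphism $\tau$ of $\R^n$ such that:
\begin{enumerate}
\item $\tau=\id$ on $\{\dist(\cdot,K)\geq4r\}$, and $\tau=\id+O_2(x)$ on $B_{8r}(x)$ for every $x\in K$;
\item if $\dist(y,K)\leq2r$, then $y\in\Sigma_{j+1}$ if and only if $\tau(y)\in\Sigma_j$;
\item $D\tau(y)$ is an orthogonal matrix for every $y\in Y$.
\end{enumerate}
The constants do not depend on $Y$.
\end{lem}

\begin{proof}
Let $y\in Y$, and take $x\in K$ within $r$ of it. By Lemma \ref{lem surfaces}, $|\pi_j(y)-y|\leq C\hat\rho(x,r)r$, and the tangent planes $T_y\Sigma_{j+1}$ and $T_{\pi_j(y)}\Sigma_j$ differ by at most $C\hat\rho(x,r)$. So there is a rigid motion $R_y$ with
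\begin{equation*}
R_y(y)=\pi_j(y),\qquad DR_y(T_y\Sigma_{j+1})=T_{\pi_j(y)}\Sigma_j,\qquad R_y=\id+O_2(x)\mbox{ on } B_r(y).
\end{equation*}
Fix $\zeta\in C_c^\infty(B_1)$ equal to $1$ near the origin. Let $\chi$ be a smooth function, equal to $1$ where $\dist(\cdot,K)\leq3r$, supported where $\dist(\cdot,K)<4r$, and with $|D^k\chi|\leq C_kr^{-k}$. Define
\begin{equation*}
g=\id+\sum_{y\in Y}\zeta\Big(\frac{\cdot-y}{r}\Big)(R_y-\id),\qquad
\tau=g+\chi\,\big[(\pi_j-\id)\circ g\circ\pi_{j+1}\big].
\end{equation*}

Let $x\in K$. The terms of the sum have disjoint supports, so \eqref{eqn doubling} gives $g=\id+O_2(x)$ on $B_{8r}(x)$. Since $(p_x-\id)\circ p_x=0$, Lemma \ref{lem surfaces} and the chain rule give $\tau=\id+O_2(x)$ on $B_{4r}(x)$. Outside the union of these balls $\tau$ is the identity, so (1) follows from \eqref{eqn doubling}. In particular $|D\tau-I|\leq C\delta\leq1/2$ everywhere, and $\tau$ is a diffeomorphism.

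If $y\in\Sigma_{j+1}$ and $\dist(y,K)\leq3r$, then $\tau(y)=\pi_j(g(y))\in\Sigma_j$. Conversely, suppose $|y-x|\leq2r$ with $x\in K$, and $\tau(y)\in\Sigma_j$. The map $\tau$ sends the part of the graph $\Sigma_{j+1}$ over $P_x\cap\overline B_{5r/2}(x)$ into the graph $\Sigma_j$, and it moves points by at most $C\delta r$. By Brouwer's theorem, the image contains the part of the graph $\Sigma_j$ over $P_x\cap B_{9r/4}(x)$. Thus it contains $\tau(y)$. Since $\tau$ is injective, $y\in\Sigma_{j+1}$. This proves (2).

At a point of a submanifold, the differential of the nearest point projection is the orthogonal projection onto the tangent plane. Hence, for $y\in Y$,
\begin{equation*}
D\tau(y)=DR_y+\big(D\pi_j(\pi_j(y))-I\big)\,DR_y\,D\pi_{j+1}(y)=DR_y ,
\end{equation*}
by the choice of $R_y$. This proves (3).
\end{proof}

\section{Flat sets are bi-Lipschitz}

We now compose the maps of Lemma \ref{lem step}. The order in which they are chosen matters. The finer deformations displace a point by about $\hat\rho\,r_j$. If we ignored this when placing the rigid points at scale $r_j$, we would make an error of order $\hat\rho^{\,2}$ at each scale, and these errors need not be summable. So we stop at a finest scale $r_J$, work upwards from it, and let $J\to\infty$ at the end.

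\begin{proof}[Proof of Theorem \ref{thm criterion}]
Let $Z_j$ be given by Lemma \ref{lem selection} with $r=r_j$.

\medskip
\noindent\emph{Step 1. Construction.} Fix $J\geq1$. For $z\in K$ write $z^*=\pi_J(z)\in\Sigma_J$, so that $|z-z^*|\leq C\delta r_J$. Put $T_J=\id$. For $j=J-1,\dots,0$ in turn, let $\tau_j$ be the map of Lemma \ref{lem step} for the set
\begin{equation*}
Y_j=\{T_{j+1}(z^*):\ z\in Z_j\},
\end{equation*}
and put $T_j=\tau_j\circ T_{j+1}$. Parts (1) and (2) of that lemma give inductively
\begin{equation}\label{eqn displacement}
|T_j-\id|\leq C\delta\sum_{i\geq j}r_i=2C\delta r_j,\qquad T_j(z^*)\in\Sigma_j\quad\mbox{for all } z\in K .
\end{equation}
In particular $Y_j\subset\Sigma_{j+1}$, and its points are within $r_j/2$ of the corresponding points of $Z_j$. So the lemma does apply at each stage.

\medskip
\noindent\emph{Step 2. The distortion telescopes.} We show by downward induction on $j$ that $T_j$ and $T_j^{-1}$ are $e^{C_1\delta}$-Lipschitz. The constant $C_1$ will depend only on $n$ and $\alpha$, and we take $\delta$ so small that $e^{C_1\delta}\leq2$.

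Assume that $T_{j+1},\dots,T_J$ are $2$-Lipschitz. Fix $\xi\in\R^n$, let $x$ be a nearest point of $K$, and let $d=|\xi-x|$. For $j\leq i<J$, let $a_i$ be the distance from $D\tau_i(T_{i+1}(\xi))$ to the orthogonal group.

If $d>5r_i$, then $T_{i+1}(\xi)$ is more than $4r_i$ away from $K$, and $a_i=0$. If $d\leq5r_i$, let $z\in Z_i$ be the point associated with $x$ in Lemma \ref{lem selection}. By \eqref{eqn displacement}, both $T_{i+1}(\xi)$ and $T_{i+1}(z^*)$ lie in $B_{8r_i}(x)$. Their distance is at most $2(d+|x-z|+r_J)$. At the second point $D\tau_i$ is orthogonal. So the bound on $D^2\tau_i$ and \eqref{eqn selection} give
\begin{equation*}
a_i\leq C\hat\rho(x,r_i)\,\frac{|x-z|+d+r_J}{r_i}
\leq C\big(\hat\rho(x,2r_i)-\hat\rho(x,r_i)\big)+C\delta\,\frac{d+r_J}{r_i}.
\end{equation*}
The point $x$ does not depend on $i$. Hence the first terms telescope, and their sum is at most $C\delta$. The second terms occur only when $r_i\geq\max\{d/5,r_J\}$, so they form a geometric series, whose sum is also at most $C\delta$. Thus $\sum_ia_i\leq C_1\delta/2$, and this fixes $C_1$.

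A matrix within $a\leq1/2$ of the orthogonal group has norm at most $e^{2a}$, and so does its inverse. By the chain rule,
\begin{equation*}
|DT_j(\xi)|\leq e^{C_1\delta},\qquad|DT_j(\xi)^{-1}|\leq e^{C_1\delta}.
\end{equation*}
Since $\xi$ is arbitrary and $T_j$ is a diffeomorphism of $\R^n$, the induction is complete.

\medskip
\noindent\emph{Step 3. The limit.} Write $\Psi_J$ for the map $T_0$ obtained from the index $J$. Along a subsequence, $\Psi_J\to\Psi$ and $\Psi_J^{-1}\to\Psi^{-1}$ locally uniformly. Here $\Psi$ is an $e^{C_1\delta}$-bi-Lipschitz homeomorphism of $\R^n$ with $|\Psi-\id|\leq C\delta$. By \eqref{eqn displacement}, $\Psi(K)\subset\Sigma_0$.

Conversely, let $\xi\in B_1$ be such that $y_0=\Psi(\xi)\in\Sigma_0$. For fixed $J$, define $y_{j+1}=\tau_j^{-1}(y_j)$. All these points lie in $B_{3/2}$. We claim that
\begin{equation*}
y_j\in\Sigma_j\quad\mbox{and}\quad\dist(y_j,K)\leq r_j\qquad\mbox{for } 0\leq j\leq J .
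\end{equation*}
This holds for $j=0$, because $\Sigma_0$ approximates $\Sigma$ within $100\delta$ in $B_{100}$. Suppose it holds for $j$. Then $y_{j+1}$ is within $2r_j=4r_{j+1}$ of some $x\in K$, so $y_{j+1}\in\Sigma_{j+1}$ by Lemma \ref{lem step}(2). By Lemma \ref{lem surfaces}(1), $y_{j+1}$ is within $C\delta r_{j+1}$ of the plane chosen at $x$ at scale $r_{j+1}$. Hence it is within $C\delta r_{j+1}$ of a point of $\Sigma$. That point lies in $B_2$, and so in $K$. This proves the claim.

Since $y_J=\Psi_J^{-1}(y_0)\to\xi$ along the subsequence, we get $\xi\in K$. Therefore $\Sigma\cap B_1=\Psi^{-1}(\Sigma_0)\cap B_1$. As $\Sigma_0$ is a plane, the theorem is proved.
\end{proof}

In the applications the hypothesis appears in the form \eqref{eqn two scales}.

\begin{cor}\label{cor two scales}
Given $A\geq1$, $\alpha\in(0,1]$ and $\eta>0$, there is $\epsilon=\epsilon(n,A,\alpha,\eta)>0$ with the following property. Let $\Sigma$ be closed, $x_0\in\Sigma$ and $\mu(B_{2R}(x_0))\leq\epsilon$. Suppose \eqref{eqn two scales} holds for all $x\in\Sigma\cap B_R(x_0)$, $r\in(0,R]$ and $\theta\in(0,1]$. Then $\Sigma$ is a $(1+\eta)$-bi-Lipschitz $m$-disc in $B_{\epsilon R}(x_0)$.
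\end{cor}

\begin{proof}
We may take $x_0=0$, $R=1$, and restrict $\mu$ to $B_2$. Let $x\in\Sigma\cap B_{100\epsilon}$ and $t\leq100\epsilon$. Put
\begin{equation*}
q=M(x,t)+t\leq101\epsilon\leq1,\qquad \theta=q^{\alpha/3},\qquad r=t/\theta\leq1 .
\end{equation*}
Then $\mu(B_r(x))\leq\frac{t+r}{t}M(x,t)\leq2q/\theta$. With $\alpha'=\alpha^2/3$, inequality \eqref{eqn two scales} gives
\begin{equation*}
\beta_\Sigma(x,t)\leq A\left(\theta^\alpha+2q^\alpha\theta^{-2}\right)\leq3A\,q^{\alpha'} .
\end{equation*}
Also $t\leq200\epsilon\,\frac{t}{t+|x|}$. Let $\nu$ be the measure obtained by adding to $\mu$ an atom of mass $200\epsilon$ at the origin, and multiplying the sum by $(3A)^{1/\alpha'}$. We have shown that
\begin{equation*}
\beta_\Sigma(x,t)\leq\Big(\int\frac{t}{t+|x-y|}\,d\nu(y)\Big)^{\alpha'} .
\end{equation*}
This inequality is preserved if we dilate $\Sigma$ by $1/\epsilon$ and push $\nu$ forward. The mass of $\nu$ is at most $C(A,\alpha)\epsilon$. So Theorem \ref{thm criterion} applies, with exponent $\alpha'$, once $\epsilon$ is small.
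\end{proof}

\section{Regular points and the singular set}

\begin{proof}[Proof of Theorem \ref{thm main}]
By Examples 1 and 2, it suffices to treat a $(J_s,\mu,a)$-minimal set $E$. Call $x\in\partial E\cap\Omega$ regular if $\beta_{\partial E}(x,r)\to0$ as $r\to0$. Let $S_E$ consist of the remaining points of $\partial E\cap\Omega$.

Since $\mu$ has no atoms, $\mu(B_r(x))\to0$ for every $x$. Letting $r\to0$ and then $\theta\to0$ in \eqref{eqn two scales}, we see that under the hypotheses of Proposition \ref{prop two scales} all points of $\partial E\cap B_R(x_0)$ are regular. At a regular point those hypotheses hold for all small $R$. So $S_E$ is relatively closed, and Corollary \ref{cor two scales} gives the parametrization near each regular point.

It remains to estimate $S_E$. We use Federer's blow up argument; for $s=1$ the bound is that of \cite{AP99}. Suppose $\mathcal H^d(S_E)>0$ for some $d\geq0$ with $d>n-n_s$. By the density theorem for the Hausdorff content $\mathcal H^d_\infty$ (see \cite{S83}), there are $x\in S_E$, $c>0$ and $t_k\to0$ such that the sets $E_k=(E-x)/t_k$ satisfy
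\begin{equation}\label{eqn content}
\mathcal H^d_\infty(S_{E_k}\cap\overline B_1)\geq c .
\end{equation}
For $d=0$ any point of $S_E$ will do.

Choose $R_k\to\infty$ so slowly that $R_kt_k\to0$ and $\mu(B_{R_kt_k}(x))^{a/2}R_k^n\to0$. Apply Lemmas \ref{lem comparison} and \ref{lem density} to $E_k$ in $B_{R_k}$. We obtain sets $F_k$ which are $\Lambda_k$-minimal in $B_{3R_k/4}$, with $\Lambda_k\to0$. In $B_{R_k/2}$, each of $\partial E_k$ and $\partial F_k$ lies within $o(1)$ of the other. By Theorem \ref{thm known}(3), a subsequence of $\partial E_k$ converges locally in the Hausdorff sense to $\partial G$, where $G$ is $0$-minimal in $\R^n$.

Near a point where $\partial G$ is $C^1$, the sets $E_k$ satisfy the hypotheses of Proposition \ref{prop two scales} for a fixed $R$ and all large $k$. Hence the sets $S_{E_k}\cap\overline B_1$ can accumulate only at singular points of $\partial G$ in $\overline B_1$. These form a compact $\mathcal H^d$-null set, and any open cover of it eventually covers $S_{E_k}\cap\overline B_1$. This contradicts \eqref{eqn content}.
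\end{proof}

\section{Allard's theorem at the critical exponent}

Let $V$ be an integral $m$-varifold, $m\geq2$, whose first variation is $X\mapsto-\int H\cdot X\,d\|V\|$. Write $\Sigma=\spt\|V\|$ and $\mu=|H|^m\|V\|$. Identifying planes with their orthogonal projections, define the tilt excess by
\begin{equation*}
e(x,r,T)=r^{-m}\int_{B_r(x)}|T_yV-T|^2\,d\|V\|(y),\qquad e(x,r)=\min_Te(x,r,T).
\end{equation*}
We need to verify \eqref{eqn two scales}. The argument is Allard's excess decay. Its usual form assumes $H\in L^p$ with $p>m$, so we give the details. We use the compactness theorem for integral varifolds and the following facts from \cite{A72,S83}. Constants depend only on $n$.

\begin{enumerate}
\item[(V1)] There is $\gamma\in(0,1)$ such that, if $x\in\Sigma$ and $\mu(B_r(x))\leq\gamma$, then $\|V\|(B_r(x))\geq\gamma r^m$ (see \cite[8.3]{A72}).
\item[(V2)] There are $\delta_A,c\in(0,1)$ such that, if $H=0$, $0\in\Sigma$ and $\|V\|(B_1)\leq(1+\delta_A)\omega_m$, then in $B_c$ the varifold is a graph of multiplicity one with $C^2$ norm at most $C$.
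\item[(V3)] For every affine $m$-plane $P$ (see \cite[Lemma 22.2]{S83}),
\begin{equation*}
e(x,r)\leq Cr^{-m-2}\int_{B_{2r}(x)}\dist(y,P)^2\,d\|V\|+Cr^{2-m}\int_{B_{2r}(x)}|H|^2\,d\|V\| .
\end{equation*}
\item[(V4)] Let $D\subset\R^m$ be a fixed ball. For every $\kappa>0$ there is $\kappa'>0$ with this property. If $\int_D|Df|^2\leq1$ and $|\int_DDf\cdot D\varphi|\leq\kappa'\sup|D\varphi|$ for all $\varphi\in C^1_c(D)$, then there is a harmonic $u$ with $\int_D|Du|^2\leq1$ and $\int_D|f-u|^2\leq\kappa$ (see \cite[Lemma 21.1]{S83}).
\end{enumerate}

For $x\in\Sigma$, call $B_r(x)$ \emph{$\sigma$-good} if $\|V\|(B_r(x))\leq(1+\sigma)\omega_mr^m$ and there is a plane $T$ such that $e(x,r,T)\leq\sigma$ and $x+T$ approximates $\Sigma$ within $\sigma r$ in $B_r(x)$. The next lemma takes the place of the monotonicity formula.

\begin{lem}\label{lem good}
For every $\sigma\in(0,\delta_A)$ there are $\epsilon_1,R_1>0$ such that the following holds. If $\|V\|(B_1)\leq(1+\delta_A/2)\omega_m$ and $\mu(B_1)\leq\epsilon_1$, then $B_r(x)$ is $\sigma$-good for all $x\in\Sigma\cap B_{R_1}$ and $r\leq R_1$.
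\end{lem}

\begin{proof}
We claim that there are $\theta\in(0,1)$ and $\epsilon_1>0$ such that the conditions
\begin{equation*}
x\in\Sigma,\qquad\|V\|(B_r(x))\leq(1+\delta_A)\omega_mr^m,\qquad\mu(B_r(x))\leq\epsilon_1
\end{equation*}
imply that $B_t(x)$ is $\sigma$-good for all $t\in[\theta^2r,\theta r]$.

Normalize $x=0$, $r=1$, fix $\theta<c/2$, and consider a sequence of counterexamples with $\epsilon_1\to0$. A subsequence converges to a stationary integral varifold. By (V1), the supports converge locally in the Hausdorff sense, so $0$ belongs to the support of the limit and (V2) applies to it. Let $T$ be its tangent plane at $0$. Along the sequence, the mass ratio minus one, the tilt excess and the relative distance to $T$ in $B_t$ have upper limits at most $C\theta$, uniformly for $t\in[\theta^2,\theta]$. This is a contradiction if $C\theta<\sigma$.

If $R_1$ is small and $x\in\Sigma\cap B_{R_1}$, the claim applies with $r=1-|x|$. Since $\sigma<\delta_A$, it then applies with $r=\theta^k(1-|x|)$ for every $k$. Taking also $R_1\leq\theta/2$ proves the lemma.
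\end{proof}

\begin{lem}\label{lem decay}
There are $\sigma\in(0,\delta_A)$, $\theta\in(0,1)$ and $C$ such that the following holds. Suppose $x\in\Sigma$, $\mu(B_r(x))\leq\gamma$, and $B_t(y)$ is $\sigma$-good for all $y\in\Sigma\cap B_r(x)$ and $t\leq r$. Then
\begin{equation*}
\beta_\Sigma(x,r/16)\leq C\,e(x,r)^{1/(m+2)},\qquad e(x,\theta r)\leq\tfrac12\,e(x,r)+C\mu(B_r(x))^{2/m}.
\end{equation*}
\end{lem}

\begin{proof}
Normalize $x=0$ and $r=1$. Assume that $e=e(0,1)\leq\sigma$ is attained by $T=\R^m\times\{0\}$, and write $y=(y',y'')$. The mass bounds force the multiplicity to be one almost everywhere in $B_1$. By (V1), $T$ is within $C\sqrt\sigma$ of the plane of the good ball $B_1$. So $T$ approximates $\Sigma$ within $C\sqrt\sigma$ in $B_1$.

\medskip
\noindent\emph{Step 1. Lipschitz approximation.} Consider the compact set
\begin{equation*}
G=\{y\in\Sigma\cap\overline B_{1/4}:\ e(y,t,T)\leq\lambda\mbox{ for all } t\leq3/4\}.
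\end{equation*}
For $y\in G$ and $t\leq3/4$, (V1) shows that $T$ is within $C\sqrt{\lambda+\sigma}$ of the plane of the good ball $B_t(y)$. We fix $\lambda=\lambda(n)$ so small that, for $\sigma\leq\lambda$,
\begin{equation}\label{eqn cone}
y+T\mbox{ approximates }\Sigma\mbox{ within } t/100\mbox{ in } B_t(y).
\end{equation}
Hence $G$ lies on the graph of a $1$-Lipschitz map $f:\R^m\to\R^{n-m}$, which we may take with $|f|\leq C\sqrt\sigma$. Vitali's lemma and the upper mass bounds give
\begin{equation}\label{eqn bad}
\|V\|(B_{1/4}\setminus G)\leq Ce .
\end{equation}
By (V1), every point of $\Sigma\cap B_{1/5}$ is then within $Ce^{1/m}$ of $G$.

Let $G'$ be the projection of $G$ to $\R^m$, and let $D=\{|y'|<1/8\}\subset\R^m$. For $p\in D\setminus G'$ put $d=\dist(p,G')$. By the above, $d\leq C(\sqrt\sigma+e^{1/m})$ is small. Take $y\in G$ with $|y'-p|=d$. By \eqref{eqn cone} with $t=2d$, there is $z\in\Sigma$ within $d/50$ of $(p,y'')$. The ball $B_{d/2}(z)$ lies in $B_{1/4}$ and projects into the disc of radius $d$ about $p$, so it misses $G$. Its mass is at least $\gamma(d/2)^m$. Applying Vitali's lemma to these discs and using \eqref{eqn bad}, we get
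\begin{equation}\label{eqn holes}
|D\setminus G'|\leq Ce .
\end{equation}
Almost everywhere on $G$, the tangent planes of $V$ and of the graph agree. Together with \eqref{eqn holes}, this gives $\int_D|Df|^2\leq Ce$.

\medskip
\noindent\emph{Step 2. Flatness.} By Poincar\'e's inequality and the Lipschitz bound, the oscillation of $f$ on $D$ is at most $Ce^{1/(m+2)}$. Since $0$ is within $Ce^{1/m}$ of $G$, we get $|f|\leq Ce^{1/(m+2)}$ on $D$. Every point of $\Sigma\cap B_{1/16}$ is within $Ce^{1/m}$ of $G$. By \eqref{eqn holes}, every point of $T\cap B_{1/16}$ is within $Ce^{1/m}$ of $G'$. This proves the first inequality.

\medskip
\noindent\emph{Step 3. Decay.} Let $h=\mu(B_1)^{1/m}$. If $h^2\geq\sigma e$, then $e(0,\theta)\leq\theta^{-m}\sigma^{-1}h^2$, which is enough. So assume $h^2<\sigma e$.

Let $\varphi\in C_c^1(D)$ and let $v$ be a unit vector normal to $T$. Test the first variation with $\varphi(y')v$, cut off in $y''$ away from $\Sigma$. On $G$, the tangential divergence of this field times the area element differs from $D(f\cdot v)\cdot D\varph i$ by at most $C|Df|^2|D\varphi|$. The remaining contributions are controlled by \eqref{eqn bad} and \eqref{eqn holes}. Thus
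\begin{equation*}
\Big|\int_DD(f\cdot v)\cdot D\varphi\Big|\leq C(e+h)\sup|D\varphi|\leq C\sqrt{\sigma e}\,\sup|D\varphi| .
\end{equation*}
Given $\kappa\in(0,1)$, if $\sigma$ is small then (V4) provides a harmonic map $u$ with $\int_D|Du|^2\leq Ce$ and $\int_D|f-u|^2\leq C\kappa e$.

Let $P$ be the graph of the first order Taylor polynomial $\ell$ of $u$ at $0$, and let $\theta\leq1/32$. On $\{|y'|<2\theta\}$ we have $|u-\ell|\leq C\theta^2\sqrt e$ and $|\ell|\leq C\sqrt\sigma$. Integrating separately over $G$ and over its complement,
\begin{equation*}
\int_{B_{2\theta}}\dist(y,P)^2\,d\|V\|\leq C(\theta^{m+4}+\kappa+\sigma)\,e .
\end{equation*}
By (V3) and H\"older's inequality,
\begin{equation*}
e(0,\theta)\leq C\theta^2e+C\theta^{-m-2}(\kappa+\sigma)\,e+Ch^2 .
\end{equation*}
It remains to choose $\theta$, then $\kappa$, then $\sigma$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm allard}]
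Take $\delta=\delta_A/2$. Let $\sigma,\theta$ be as in Lemma \ref{lem decay}, let $\epsilon_1,R_1$ be as in Lemma \ref{lem good}, and suppose $\epsilon\leq\min\{\epsilon_1,\gamma\}$. For $x\in\Sigma\cap B_{R_1/2}$ and $r\leq R_1/2$, iterating Lemma \ref{lem decay} gives
\begin{equation*}
\beta_\Sigma(x,\theta^kr/16)^{m+2}\leq C\,e(x,\theta^kr)\leq C\big(2^{-k}+\mu(B_r(x))^{2/m}\big)\qquad\mbox{for all } k\geq0 .
\end{equation*}
By \eqref{eqn beta}, this implies \eqref{eqn two scales} with $x_0=0$, $R=R_1/2$, and $A,\alpha$ depending only on $n$. We conclude by Corollary \ref{cor two scales}, after decreasing $\epsilon$ in terms of $\eta$.
\end{proof}

\begin{cor}\label{cor graphs}
Let $U\subset\R^m$ be open, $m\geq2$, and let $f\in W^{2,m}(U)$ be real valued. For every $\eta>0$, the graph of $f$ is a $(1+\eta)$-bi-Lipschitz $m$-disc in a ball around each of its points.
\end{cor}

\begin{proof}
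For smooth $f$ one has $|H|\leq C|D^2f|(1+|Df|^2)^{-1/2}$, and hence $\int|H|^m\,d\mathcal H^m\leq C\int|D^2f|^m$. By approximation, the graph of any $f\in W^{2,m}$ is an integral varifold with generalized mean curvature in $L^m_{loc}$.

Fix a point $x=(x',f(x'))$, and let $D_r\subset\R^m$ be the disc of radius $r$ about $x'$. By the Sobolev--Poincar\'e inequality there is an affine function $\ell$ with
\begin{equation*}
r^{-1}\sup_{D_r}|f-\ell|+r^{-m}\int_{D_r}|Df-D\ell|\leq\kappa_r:=C\|D^2f\|_{L^m(D_r)} .
\end{equation*}
Let $Q\subset D_r$ be the projection of the part of the graph of $f$ in $B_r(x)$. The graph of $\ell$ over $Q$ lies in $B_{(1+\kappa_r)r}(x)$. Therefore
\begin{equation*}
\int_Q\sqrt{1+|Df|^2}\leq\int_Q\sqrt{1+|D\ell|^2}+\kappa_rr^m\leq\big(\omega_m(1+\kappa_r)^m+\kappa_r\big)r^m .
\end{equation*}
As $r\to0$, both $\kappa_r$ and the integral of $|H|^m$ over the graph in $B_r(x)$ tend to zero. So Theorem \ref{thm allard} applies in $B_r(x)$ for small $r$.
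\end{proof}

\end{document}
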